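\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}\newcommand{\cD}{\mathcal D}\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}\newcommand{\cR}{\mathcal R}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}\newcommand{\Av}{\operatorname{Av}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{On the complete break-up of many-body Coulomb systems in time periodic electric fields of arbitrary strength}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an atom with any number of electrons, or a molecule with moving nuclei, in a monochromatic electric field which is not circularly polarized. For every nonzero amplitude and every frequency, the monodromy operator has purely absolutely continuous spectrum and, in time average, every pair of particles separates. Finitely many harmonics are allowed. The proof uses the sign behind the Fermi golden rule, and replaces the usual nondegeneracy hypothesis by a Liouville theorem in complex time.
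\end{abstract}

\section{Introduction}

For $x=(x_1,\dots,x_n)\in(\R^3)^n$ and $\ell\in\R^n$ put $x_\ell=\sum_j\ell_jx_j\in\R^3$. We study the Schr\"odinger equation
\begin{equation}\label{main}
i\psi_t=\big(-\Delta+V+\cE(t)\cdot x_d\big)\psi,\qquad V(x)=\sum_\alpha\frac{q_\alpha}{|x_{\ell_\alpha}|}.
\end{equation}
The sum is finite, $q_\alpha\in\R$ and $d\in\R^n$. There are three hypotheses.
\begin{itemize}
\item[(H1)] The vectors $\ell_\alpha$ are nonzero and span $\R^n$.
\item[(H2)] If $q_\alpha<0$, then $\ell_\alpha\cdot d\ne0$.
\item[(H3)] $\cE(t)=\Re\big(\mathbf e\sum_{j=1}^Ma_je^{-ij\omega t}\big)$, where $\omega>0$, $a_j\in\C$, $a_M\neq0$, and $\mathbf e\in\C^3$ satisfies $\mathbf e_1^2+\mathbf e_2^2+\mathbf e_3^2\ne0$.
\end{itemize}

\begin{theorem}\label{thm}
Assume (H1)--(H3).
\begin{itemize}
\item[(a)] The monodromy operator $\psi(0)\mapsto\psi(2\pi/\omega)$ has purely absolutely continuous spectrum in $L^2(\R^{3n})$. In particular there are no Floquet bound states.
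\item[(b)] For every solution with $\psi(0)\in L^2$, every $\alpha$ and every $R>0$,
\begin{equation}\label{break}
\lim_{\tau\to\infty}\frac1\tau\int_0^\tau\!\!\int_{|x_{\ell_\alpha}|\le R}|\psi(t,x)|^2\,dx\,dt=0.
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
(H1) and (H2) hold for all atoms and ions. For $n$ electrons and a fixed nucleus, $d$ is a nonzero multiple of $(1,\dots,1)$, and the attractive terms correspond to the basis vectors $\ell=e_j$. So \eqref{break} says that, in time average, the atom loses \emph{all} its electrons.

They also hold for any system of particles with finite masses $m_j$ and charges $Q_j$. In mass weighted coordinates $\ell_{ij}=e_i/\sqrt{2m_i}-e_j/\sqrt{2m_j}$ and $d_j=-Q_j/\sqrt{2m_j}$. Removing the center of mass means projecting on the span of the $\ell_{ij}$. We have $\ell_{ij}\cdot d=Q_j/2m_j-Q_i/2m_i$, which is nonzero if $Q_iQ_j<0$. Spin and statistics do not affect the conclusions.
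\end{remark}

\begin{remark}
(H3) covers all nonzero monochromatic fields with linear or noncircular elliptic polarization, and all nonzero linearly polarized trigonometric polynomials of mean zero. No smallness, nonresonance or genericity is assumed. Eigenvalues at thresholds are excluded too.
\end{remark}

\begin{remark}
We do not treat circular polarization or several clamped nuclei. We obtain no decay rate, and we do not remove the time average in \eqref{break}.
\end{remark}

A related problem is treated in a paper by Cuccagna \cite{Cu} on small solutions of a periodically forced nonlinear Schr\"odinger equation. There time is made into a coordinate, and the hamiltonian structure shows that the mass lost by the discrete modes is, to leading order, a nonnegative quadratic form. Scattering follows if this form is nondegenerate, which is hypothesis (H9) of \cite{Cu}. In \eqref{main} there is no small parameter, and hence no normal form, but the mass flux also has a sign. It shows that an obstruction to decay yields a solution which is both outgoing and incoming. In place of (H9) we prove that no such solution exists, see Theorem \ref{rigid}.

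For weak fields, bound states were shown to turn into resonances by Yajima \cite{Y2}, by Graffi and Yajima \cite{GY} for the Coulomb potential, and by Graffi, Grecchi and Silverstone \cite{GGS} for atoms. For many-body systems in fields of any size, the closest work is by M\o ller and Skibsted \cite{MS}; see also \cite{FMS,Sk}. They prove a limiting absorption principle, exponential decay of nonthreshold eigenfunctions and a second order perturbation theory, but do not decide whether eigenfunctions exist. Ionization at arbitrary amplitude was proved by Costin, Lebowitz and Stucchio \cite{CLS} for a delta potential on the line in a dipole field, and by Costin, Lebowitz and Tanveer \cite{CLT} for one Coulomb particle with a compactly supported, nondipole forcing. We know of no earlier result excluding Floquet bound states at arbitrary amplitude for helium or any larger atom. The contribution of Theorem \ref{thm} is the many-body case $n\ge2$; the case $n=1$ enters as the first step of an induction.

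Several tools are borrowed. Complex scaling is due to \cite{AC,BC}, and to \cite{Y2} for Floquet operators. Scaling by large angles was used by Balslev \cite{B} and Simon \cite{Si} to exclude positive eigenvalues. Continuing a Floquet state in $z=e^{-i\omega t}$ and applying the Phragm\'en--Lindel\"of theorem is the method of \cite{CLS}, where the state is given by explicit series. Localization and induction on subsystems are standard in many-body theory. Our main device is to tie the dilation parameter to complex time. The virial identity then gives a differential inequality for the logarithm of the norm, in any number of variables.

Some notation. The product $\langle\cdot,\cdot\rangle$ is antilinear in its first entry, and $\|\cdot\|$ is an $L^2$ norm or the associated operator norm. We write $T=-\Delta$ and $p=-i\nabla$, and $k$ is the Fourier variable. We often use Hardy's inequality $\||x_\ell|^{-1}u\|\lesssim\|\nabla u\|$, which gives $\|Vu\|\lesssim\|\nabla u\|$.

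\section{Well posedness and Floquet structure}

Rescaling $t$ and $x$ preserves (H1)--(H3), so we take $\omega=1$. Let $A$ be the primitive of $\cE$ with mean zero, and set
\[
\psi=\exp\Big(-iA(t)\cdot x_d-i|d|^2\int_0^t|A|^2\Big)u .
\]
Then \eqref{main} becomes
\begin{equation}\label{vel}
iu_t=(T+V+b(t)\cdot P)u,\quad P=\sum_jd_jp_j,\quad b=-2A=\sum_{0<|j|\le M}b_je^{-ijt}.
\end{equation}
Here $b_j\in\C\mathbf e$ for $j>0$, and $b_M\neq0$. Solutions of \eqref{main} are defined through this formula. Put $\mathbb T=\R/2\pi\Z$ and
\[
\cH=L^2(\mathbb T\times\R^{3n}),\qquad \cD=\{u\in\cH:\ u_t,\ \Delta u\in\cH\}.
\]
The following facts are standard, see \cite[Section X.12]{RS} and \cite{H,Y1}.

\begin{theorem}\label{wp}
Equation \eqref{vel} has a strongly continuous unitary propagator $U(t,s)=U(t+2\pi,s+2\pi)$, which preserves $H^2$. The formula $(e^{-i\sigma K}f)(t)=U(t,t-\sigma)f(t-\sigma)$ defines a selfadjoint operator $K$ in $\cH$. The space $\cD$ is a core, and on it
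\[
K=-i\partial_t+T+V+b(t)\cdot P .
\]
The operator $e^{-2\pi iK}$ is unitarily equivalent to $1\otimes\cM$, where $\cM=U(2\pi,0)$.
\end{theorem}

Up to a phase, $\cM$ is unitarily equivalent to the monodromy of \eqref{main}. We expand $u=\sum_mu_me^{-imt}$ and write $u_\perp=u-u_0$.

A \emph{subsystem} is a subspace $Y\subset\R^n$ spanned by some of the $\ell_\alpha$; we allow $Y=\{0\}$. An orthogonal change of coordinates in $\R^n$ splits $x=(y,y')$ along $Y\oplus Y^\perp$. Let $V^Y$ be the sum of the terms of $V$ with $\ell_\alpha\in Y$. It depends only on $y$. Together with the projection of $d$ on $Y$, it defines a system in the variable $y$ which again satisfies (H1)--(H3). Its operators are denoted by $K^Y,U^Y,\cM^Y$. The operators in all the variables, with $V$ replaced by $V^Y$, are denoted by $K_Y,U_Y$.

\section{Complex transformations}

\subsection{Dilations and rotations}

Let $D=x\cdot\nabla+3n/2$. It is skewadjoint, and we define $S(\zeta)=e^{\zeta D}$, $\zeta\in\C$, by the spectral theorem.

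Choose axes in $\R^3$ with $\mathbf e_3=0$. Let $b^\chi$ be the vector $b$ rotated by the angle $\chi$ about the third axis. Let $O(\chi)$ be the simultaneous rotation of all the $x_j$ for which $O(\chi)(b\cdot P)O(-\chi)=b^\chi\cdot P$. It commutes with $T$, $V$ and $S$. Both $b^\chi$ and $O(\chi)$ extend to complex $\chi$.

The numbers $\mathbf e_1\pm i\mathbf e_2$ are nonzero by (H3), and rotation multiplies them by $e^{\pm i\chi}$. Choose $\chi_0\in i\R$ so that their moduli become equal. Then $\mathbf e^{\chi_0}$ is a complex multiple of a real vector. Hence
\begin{equation}\label{X}
b_j^{\chi_0}\cdot P=\mathfrak g_jX\quad(1\le j\le M),\qquad \mathfrak g_j\in\C,\quad \mathfrak g_M\ne0,
\end{equation}
where $X$ is a \emph{real} constant vector field. For linear polarization $\chi_0=0$.

Set $G(\zeta,\chi)=S(\zeta)O(\chi)$. For real parameters, conjugating $K$ by $G$ gives
\[
K(\zeta,\chi)=-i\partial_t+e^{-2\zeta}T+e^{-\zeta}V+e^{-\zeta}b^\chi(t)\cdot P .
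\]
This formula defines an entire family of bounded operators $\cD\to\cH$. For $0<\vartheta<\pi/2$ we have
\begin{equation}\label{sector}
|e^{-2i\vartheta}\tau-\xi|\ge c_\vartheta(\tau+|\xi|)\qquad(\tau\ge0,\ \Im\xi\ge0).
\end{equation}
By Hardy's inequality and a Neumann series, $K(i\vartheta,\chi)-\lambda:\cD\to\cH$ is therefore invertible for large $\Im\lambda$. So is its formal adjoint. Thus $K(i\vartheta,\chi)$ is closed on $\cD$, with adjoint $K(-i\vartheta,\bar\chi)$. From now on
\[
\theta=\pi/3,\quad c=e^{-i\theta},\quad K_\chi=K(i\theta,\chi),\quad G_\chi=G(i\theta,\chi)\qquad(\chi=\pm\chi_0).
\]
Let $\cA\subset\cH$ be the dense space of vectors with bounded spectral support for the generators of $S$ and $O$. Each $G(\zeta,\chi)$ maps $\cA$ onto itself.

\begin{lemma}\label{ac}
For $\Im\lambda$ large, $\chi=\pm\chi_0$ and $f,g\in\cA$,
\begin{equation}\label{id}
\langle g,(K-\lambda)^{-1}f\rangle=\langle G_\chi^{-1}g,(K_\chi-\lambda)^{-1}G_\chi f\rangle .
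\end{equation}
\end{lemma}
\begin{proof}
For $0<\vartheta\le\theta$,
\[
\Im\langle u,K(i\vartheta,0)u\rangle\le-\sin2\vartheta\,\|\nabla u\|^2+C\sin\vartheta\,\|\nabla u\|\|u\|\le C'\|u\|^2 .
\]
So $\|(K(i\vartheta,0)-\lambda)u\|\ge\|u\|$ for $\Im\lambda\ge C'+1$. The operator is invertible somewhere in this half plane, hence everywhere in it. Take $\Im\lambda$ so large that $K(i\theta,\chi)-\lambda$ is also invertible on the segment $\chi\in[-\chi_0,\chi_0]$. The function
\[
\langle G(\bar\zeta,\bar\chi)g,(K(\zeta,\chi)-\lambda)^{-1}G(\zeta,\chi)f\rangle
\]
is holomorphic near the connected set of parameters just considered. It is invariant under real shifts of $(\zeta,\chi)$, so it is constant.

As $\vartheta\downarrow0$, the vectors $(K(i\vartheta,0)-\lambda)^{-1}S(i\vartheta)f$ stay bounded. A weak limit $u$ satisfies $\langle(K-\bar\lambda)v,u\rangle=\langle v,f\rangle$ for $v\in\cD$. Since $\cD$ is a core, $u=(K-\lambda)^{-1}f$.
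\end{proof}

\subsection{Continuation in complex time}

Introduce the Fourier multipliers
\[
\Lambda_\lambda=(|k|^2+|m+\lambda|)^{1/2}.
\]
Let $\cX$ be the completion of $\cD$ in the norm $\|\Lambda_0u\|$. If $u\in\cX$, then $u_0\in\dot H^1$, while $u_\perp$, $\nabla u$ and $Vu$ belong to $\cH$. Restriction from $\cX$ to $L^2(\mathbb T\times\{|x|<R\})$ is compact. Equations for elements of $\cX$ are meant in distributions.

\begin{lemma}\label{top}
Let $d\neq0$. If $\phi\in\cX$ solves $(K(\zeta,\chi)-\lambda)\phi=0$ and $\phi_m=0$ for all large positive $m$, then $\phi=0$.
\end{lemma}
\begin{proof}
If $m$ is the largest index with $\phi_m\ne0$, the equation for the mode $m+M$ reads $b_M^\chi\cdot P\phi_m=0$. The symbol of $b_M^\chi\cdot P$ is a nonzero linear function. So $\phi_m=0$, a contradiction.
\end{proof}

The main result of this section says that a nonzero solution cannot be both outgoing and incoming.

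\begin{theorem}\label{rigid}
Let $d\ne0$ and $\lambda\in\R$. Let $\phi^\pm\in\cX$ solve $(K(\pm i\theta,\chi_0)-\lambda)\phi^\pm=0$. Suppose that for all $m\ge1$ the mode $\phi_m^-$ is in the domain of $S(2i\theta)$, and $\phi_m^+=S(2i\theta)\phi_m^-$. Then $\phi^\pm=0$.
\end{theorem}

We first isolate the virial inequality.

\begin{lemma}\label{virial}
Let $0<a_0\le a\le2$, $E\ge1$ and $a',E'\in\R$. Let $L=(a+ia')T+D+X'$, with $X'$ a real constant vector field. For $v\in H^2$ with $Dv\in H^2$ put
\[
Q(v)=\|(aT-E)v\|^2+2a\|\nabla v\|^2 .
\]
Then
\begin{equation}\label{v1}
\|(L-E-iE')v\|^2\ge Q(v)\ge(2E-1)\|v\|^2 .
\end{equation}
For each $\delta>0$ there is $C=C(\delta,a_0,V)$ such that
\begin{equation}\label{v2}
\|Vv\|\le\delta\,Q(v)^{1/2}+C\|v\| .
\end{equation}
\end{lemma}
\begin{proof}
Put $B=ia'T+D+X'-iE'$. We have $\Re\langle v,Bv\rangle=0$ and
\[
\Re\langle Tv,Bv\rangle=\Re\langle Tv,Dv\rangle=\|\nabla v\|^2.
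\]
Hence $\|(aT-E)v+Bv\|^2=Q(v)+\|Bv\|^2$. Moreover
\[
Q(v)=\int\big((a|k|^2-E+1)^2+2E-1\big)|\hat v|^2dk .
\]
This proves \eqref{v1}.

For one term of $V$, choose orthonormal coordinates $(y,y')$ with $y\in\R^3$ proportional to $x_{\ell_\alpha}$. By Plancherel in $y'$ and Cauchy--Schwarz,
\[
\sup_y\|v(y,\cdot)\|^2\lesssim Q(v)\sup_{E_1\le E}\int_{\R^3}\frac{d\xi}{(a|\xi|^2-E_1)^2+E}.
\]
Substitute $\sigma=a|\xi|^2$ and use $\sqrt\sigma\le\sqrt E+\sqrt{|\sigma-E_1|}$. The integral is then at most $C(a_0)(1+E^{-1/4})$. Since $|y|^{-1}$ is the sum of a bounded function and a function of arbitrarily small $L^2(\R^3)$ norm, \eqref{v2} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
\emph{Step 1: a generating function.} By \eqref{sector} and the equation, $\phi_\perp^\pm\in\cD$. Pair the equation of the mode $m$ with $\phi_m^\pm$. For large $m$, \eqref{sector} gives
\[
\|\nabla\phi_m^\pm\|+m^{1/2}\|\phi_m^\pm\|\lesssim\max_{|j|\le M}\|\phi^\pm_{m-j}\|.
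\]
So $n_m=\sup_{j\ge m}\|\phi_j^\pm\|$ satisfies $n_m\le Cm^{-1/2}n_{m-M}$. Iterating, and using the equation once more,
\begin{equation}\label{decay}
\|\phi_m^\pm\|_{H^2}\le C^m(m!)^{-1/(2M)}\qquad(m\ge1).
\end{equation}

For $m\ge1$ put $\phi_m(\zeta)=S(\zeta+i\theta)\phi_m^-$. This $L^2$ valued function is bounded and continuous for $|\Im\zeta|\le\theta$, holomorphic inside, and equals $\phi_m^\pm$ at $\pm i\theta$. Apply the three lines theorem to $\phi_m(\zeta)$ and to $e^{-2\zeta}\langle Tg,\phi_m(\zeta)\rangle$, $g\in H^2$; the latter grows at most exponentially. We obtain
\[
\|\phi_m(\zeta)\|+e^{-2\Re\zeta}\|T\phi_m(\zeta)\|\lesssim\max_\pm\|\phi_m^\pm\|_{H^2}.
\]
So $\phi_m(\zeta)$ is holomorphic in $H^2$, and $\partial_\zeta\phi_m=D\phi_m$. For $m>M$,
\[
(m+\lambda)\phi_m=(e^{-2\zeta}T+e^{-\zeta}V)\phi_m+e^{-\zeta}\sum_jb_j^{\chi_0}\cdot P\phi_{m-j}.
\]
Indeed this holds on the boundary of the strip, and extends inside after testing against $H^2$.

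Let $\Phi(z,\zeta)=\sum_{m>M}z^m\phi_m(\zeta)$. By \eqref{decay} it is holomorphic on $\C\times\{|\Im\zeta|<\theta\}$ with values in $H^2$, and
\begin{equation}\label{order}
\|\Phi(z,\zeta)\|\le C\exp(C|z|^{2M}).
\end{equation}
With $\mathfrak g(z)=\sum_{j=1}^M\mathfrak g_jz^j$, formula \eqref{X} yields
\begin{equation}\label{Phi}
z\partial_z\Phi=\Big(e^{-2\zeta}T-\lambda+e^{-\zeta}\Big(V+\mathfrak g(z)X+\sum_{j<0}z^jb_j^{\chi_0}\cdot P\Big)\Big)\Phi+\varrho .
\end{equation}
Here $\varrho$ is a finite sum of terms $\pm e^{-\zeta}z^lb_j^{\chi_0}\cdot P\phi_m(\zeta)$ with $1\le l,m\le2M$. So $\|\varrho\|\lesssim|z|^{2M}$ for $|z|\ge1$.

\emph{Step 2: tying the dilation to time.} Let $\Gamma(z)=\sum_j\mathfrak g_jz^j/j$. Near infinity $\Gamma^{1/M}$ has a conformal branch. So for each of the $2M$ numbers $\sigma$ with $\sigma^M=\pm M/\mathfrak g_M$ there is a function $z(w)$, holomorphic for large $\Re w$, such that
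\[
\Gamma(z(w))=\pm e^w,\qquad z(w)=\sigma e^{w/M}(1+o(1))\quad\text{as }\Re w\to\infty .
\]
The function $\gamma=z'/z$ satisfies $\gamma\,\mathfrak g(z)=\pm e^w$ and $\gamma\to1/M$.

Fix one such branch and $\theta_1\in(\pi/4,\pi/3)$. For $w=s+i\vartheta$ with $|\vartheta|\le\theta_1$ and $s\ge s_0$, where $s_0$ is large, define
\[
\Theta(w)=\Phi(z(w),w),\qquad v=S(-s)\Theta(w)=\Phi(z(w),i\vartheta),\qquad \Psi=\log\|\Theta\| .
\]
Note that $\|v\|=\|\Theta\|$. By \eqref{Phi},
\begin{equation}\label{L}
\begin{gathered}
S(-s)\Theta'=Lv+r,\qquad L=\gamma e^{-2i\vartheta}T+D\pm e^sX,\\
\|r\|\lesssim\|Vv\|+e^{-s/M}\|\nabla v\|+\|v\|+e^{2s}.
\end{gathered}
\end{equation}
The point of the choice of $z(w)$ is that the large term $e^sX$ is skewsymmetric.

Put $a=\Re(\gamma e^{-2i\vartheta})$. On the lines $\vartheta=\pm\theta_1$, $a$ is negative and bounded away from $0$. There \eqref{L} and Hardy's inequality give $\partial_s\|\Theta\|^2\le C\|\Theta\|^2+Ce^{4s}$. So $\Psi$ is bounded above by a linear function of $s$ on these lines.

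Where $\Theta\neq0$, put $\kappa=\langle\Theta,\Theta'\rangle/\|\Theta\|^2$. Since $\Theta$ is holomorphic,
\[
\partial_s\Psi=\Re\kappa,\qquad \Psi_{ss}+\Psi_{\vartheta\vartheta}=2\,\frac{\|(L-\kappa)v+r\|^2}{\|v\|^2}\ge0 .
\]
Suppose that $|\vartheta|\le\pi/6$, $\Psi\ge2s$ and $E:=\partial_s\Psi\ge E_0$. Then $1/(4M)\le a\le2$ and $e^{2s}\le\|v\|$. If $s_0$ and $E_0$ are large enough, Lemma \ref{virial} and \eqref{L} give $\|r\|\le Q(v)^{1/2}/10$. Therefore, at such points,
\begin{equation}\label{key}
\Psi_{ss}+\Psi_{\vartheta\vartheta}\ge2\,(0.9)^2(2E-1)\ge3\,\partial_s\Psi .
\end{equation}

\emph{Step 3: a maximum principle.} Choose $C_1\ge\max(E_0,2)$ and $C_2\ge0$ with $\Psi\le C_1s+C_2$ on the boundary of the half strip $s\ge s_0$, $|\vartheta|\le\theta_1$. Let $h_0(\vartheta)=1$ for $|\vartheta|\le\pi/6$, and $h_0(\vartheta)=\cos(3|\vartheta|-\pi/2)$ otherwise. It is $C^1$ and positive on $[-\theta_1,\theta_1]$. For $\epsilon>0$ put
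\[
h=C_1s+C_2+\epsilon e^{5s/2}h_0(\vartheta).
\]
By \eqref{order}, $\Psi\le Ce^{2s}$. So if $\Psi-h$ is positive somewhere, it has a positive interior maximum. At that point $\Psi\ge2s$ and $\partial_s\Psi=\partial_sh\ge E_0$.

If $|\vartheta|>\pi/6$ there, then
\[
0\le\Psi_{ss}+\Psi_{\vartheta\vartheta}\le(\tfrac{25}4-9)\epsilon e^{5s/2}h_0<0 .
\]
If $|\vartheta|\le\pi/6$, compare second derivatives from the side where $h_0=1$. By \eqref{key},
\[
\tfrac{15}2\epsilon e^{5s/2}\le3\,\partial_sh\le\Psi_{ss}+\Psi_{\vartheta\vartheta}\le\tfrac{25}4\epsilon e^{5s/2}.
\]
Both cases are impossible. Letting $\epsilon\to0$ we find, with constants which we take common to all branches,
\begin{equation}\label{poly}
\|\Phi(z(w),i\vartheta)\|\lesssim|z(w)|^{MC_1}\qquad(s\ge s_0,\ |\vartheta|\le\theta_1).
\end{equation}

\emph{Step 4: Liouville's theorem.} Let $g\in L^2(\R^{3n})$ have bounded spectral support for $D$. The entire function
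\[
F(z)=\langle g,\Phi(z,0)\rangle=\langle S(-i\vartheta)g,\Phi(z,i\vartheta)\rangle
\]
has order at most $2M$. Fix $\theta_2\in(\pi/4,\theta_1)$. By \eqref{poly}, $F=O(|z|^{MC_1})$ at infinity in the $2M$ sectors $|\arg(z/\sigma)|\le\theta_2/M$. The remaining sectors have opening $(\pi-2\theta_2)/M<\pi/(2M)$. By the Phragm\'en--Lindel\"of theorem the bound holds there too. So $F$ is a polynomial of degree at most $MC_1$, a number independent of $g$. Hence $\phi_m^\pm=0$ for large $m$, and Lemma \ref{top} concludes the proof.
\end{proof}

\section{Dispersion}

Let $\Sigma=\{\lambda\ne0:\ \pi/3\le\arg\lambda\le\pi/2\}$. Since $-c^2=e^{i\pi/3}$,
\begin{equation}\label{Sigma}
\Sigma-c^2\tau\subset\Sigma\quad(\tau\ge0),\qquad \Im(\bar c\lambda)\ge|\lambda|/2\quad(\lambda\in\Sigma).
\end{equation}

\begin{theorem}\label{bound}
Let $\mu\in\R$ and $\chi=\pm\chi_0$. For $\lambda\in\mu+\Sigma$ the operator $K_\chi-\lambda$ is invertible, and
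\begin{equation}\label{E}
\sup_{\lambda\in\mu+\Sigma}\|\Lambda_\lambda(K_\chi-\lambda)^{-1}\Lambda_\lambda\|<\infty .
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm}(a), given Theorem \ref{bound}]
By analytic continuation \eqref{id} holds for $\Im\lambda>0$. Let $f\in\cA$ and $F(\lambda)=\langle f,(K-\lambda)^{-1}f\rangle$. If $\mu\notin\Z$, then $\Lambda_{\mu+i\epsilon}\gtrsim1$, so $F(\mu+i\epsilon)$ stays bounded as $\epsilon\downarrow0$. The singular part of the spectral measure of $f$ is carried by the points where $\Im F(\mu+i\epsilon)\to\infty$, hence by $\Z$. For $\mu\in\Z$, dominated convergence gives
\[
\epsilon|F(\mu+i\epsilon)|\lesssim\|\epsilon^{1/2}\Lambda_{\mu+i\epsilon}^{-1}G_\chi^{-1}f\|\,\|\epsilon^{1/2}\Lambda_{\mu+i\epsilon}^{-1}G_\chi f\|\to0,
\]
so there is no atom at $\mu$. Thus $K$ is absolutely continuous, and so is $\cM$ by Theorem \ref{wp}.
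\end{proof}

We prove Theorem \ref{bound} by induction on $n$. For $n=0$ the operator is $-i\partial_t$ and the claim is trivial. For any $n$, the part of $\mu+\Sigma$ where $|\lambda|$ is large is covered by \eqref{sector} and a Neumann series, since
\[
\|\Lambda_\lambda^{-1}(V+b^\chi\cdot P)\Lambda_\lambda^{-1}\|\lesssim(\Im\lambda)^{-1/2}.
\]
If $d=0$, then $V\ge0$ by (H2) and the modes decouple. The number $c^2\|\nabla v\|^2+c\langle v,Vv\rangle$ has argument in $[-2\pi/3,-\pi/3]$. Hence
\[
|\langle v,(c^2T+cV-m-\lambda)v\rangle|\gtrsim\|\nabla v\|^2+|m+\lambda|\|v\|^2\qquad(\Im\lambda>0),
\]
which gives the theorem in this case. So we assume that $d\ne0$ and that the theorem holds for all proper subsystems. Three things remain to be done.
\begin{itemize}
\item[(i)] Add free variables to a subsystem.
\item[(ii)] Show that approximate solutions cannot escape to infinity.
\item[(iii)] Use the sign of the mass flux to turn a failure of \eqref{E} into a solution forbidden by Theorem \ref{rigid}.
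\end{itemize}

\subsection{Reduction to a bounded region}

In this subsection $\widetilde K$ stands for $K_\chi$, and $\widetilde K^Y,\widetilde K_Y$ for the corresponding deformations of $K^Y,K_Y$. Both lemmas also hold for the adjoints. For these one uses the adjoint of \eqref{E} for the subsystems, and replaces $c$, $b^\chi(t)$ and $\lambda$ by their conjugates in the proofs.

\begin{lemma}\label{free}
If $Y$ is a proper subsystem, then $\|\Lambda_\lambda u\|\lesssim\|\Lambda_\lambda^{-1}(\widetilde K_Y-\lambda)u\|$, uniformly in $u\in\cD$ and $\lambda\in\mu+\Sigma$.
\end{lemma}
\begin{proof}
Take the Fourier transform in $y'$, with dual variable $k'$, and put $\tau=|k'|^2$. The fiber operator is
\[
\widetilde K^Y-\lambda'+\beta(t),\qquad \lambda'=\lambda-c^2\tau\in\mu+\Sigma .
\]
Here $\beta$ is a scalar trigonometric polynomial of mean zero, linear in $k'$. By \eqref{sector}, $|m+\lambda'|\approx\tau+|m+\lambda|$. So on the fiber $\Lambda_\lambda$ is comparable to the weight $\Lambda_{\lambda'}$ of the subsystem, and without $\beta$ the estimate is the induction hypothesis.

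For large $\tau$ the term $\beta=O(\tau^{1/2})$ is absorbed, because $\Lambda_\lambda^2\ge\tau$. For bounded $\tau$ we remove it by conjugating with $F=\exp(i\int_0^t\beta)$. This function is periodic, and $F^{\pm1}=1+O(\tau^{1/2})$ in $C^2(\mathbb T)$. If $F_j$ are its Fourier coefficients,
\[
\|\Lambda_\lambda Fu\|\le\sum_j|F_j|\big(\|\Lambda_\lambda u\|+|j|^{1/2}\|u\|\big)\lesssim\|\Lambda_\lambda u\|+\tau^{1/2}\|u\|\lesssim\|\Lambda_\lambda u\| .
\]
The same holds for $F^{-1}$ and, by duality, for the weight $\Lambda_\lambda^{-1}$.
\end{proof}

Let $\lambda_\nu\in\mu+\Sigma$ converge to $\lambda_*$. Multiplication by $e^{it}$ shifts the spectral parameter by one, so we may assume $|\Re\lambda_*|\le1/2$. Write $\Lambda=\Lambda_{\lambda_\nu}$, and take $\nu$ large. Then $\Lambda_0\lesssim\Lambda$. For the variable $y$ of any nonzero subsystem, Hardy's inequality and duality give
\begin{equation}\label{hardy}
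\begin{gathered}
\|\nabla u\|+\||y|^{-1}u\|+\|u_\perp\|\lesssim\|\Lambda u\|,\\
\|\Lambda^{-1}\nabla f\|\lesssim\|f\|,\qquad\|\Lambda^{-1}f\|\lesssim\||y|f\|,\qquad\|\Lambda^{-1}f_\perp\|\lesssim\|f\| .
\end{gathered}
\end{equation}

\begin{lemma}\label{compact}
There is a ball in $\R^{3n}$, with indicator function $\one_B$, such that for all large $\nu$ and all $u\in\cD$
\begin{equation}\label{SF}
\|\Lambda u\|\lesssim\|\Lambda^{-1}(\widetilde K-\lambda_\nu)u\|+\|\one_Bu\| .
\end{equation}
\end{lemma}
\begin{proof}
Otherwise, along a subsequence, there are $u=u^{(\nu)}$ such that
\[
\|\Lambda u\|=1,\qquad \|\Lambda^{-1}f\|\to0\ \text{ for } f=(\widetilde K-\lambda_\nu)u,\qquad u\to0\ \text{ in }L^2_{\rm loc}.
\]
All limits below are as $\nu\to\infty$.

\emph{Step 1.} We claim that for every nonzero subsystem $Y$ and every $R$,
\begin{equation}\label{tube}
\|\one_{|y|\le R}\,u\|\to0 .
\end{equation}
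This is true for $Y=\R^n$. Let $Y$ be proper, and assume it for all larger subsystems. Given $\delta\in(0,1)$, take a logarithmic cutoff $J_1\in C_c^\infty$ in the variable $y$, with $0\le J_1\le1$, $J_1=1$ for $|y|\le R$, and $|\nabla J_1|\le\delta/|y|$. Let $\eta\in C_c^\infty(\R^3)$ equal $1$ near $0$, with $0\le\eta\le1$, and put
\[
J=J_1(y)\prod_{\ell_\alpha\notin Y}\big(1-\eta(x_{\ell_\alpha}/\rho)\big).
\]
For $\rho$ large, $|\nabla J|\le2\delta/|y|$ and $|(V-V^Y)J|\le\delta/|y|^2$. We have
\begin{multline*}
(\widetilde K_Y-\lambda_\nu)(Ju)=Jf-c(V-V^Y)Ju\\
-c^2\big(\operatorname{div}(u\nabla J)+\nabla J\cdot\nabla u\big)+c\,(b^\chi\cdot PJ)(u_0+u_\perp).
\end{multline*}
Multiplication by $J$ is bounded in the norms $\|\Lambda^{\pm1}\cdot\|$, so $\|\Lambda^{-1}Jf\|\to0$. By \eqref{hardy}, each other term on the right is $O(\delta)$ in the norm $\|\Lambda^{-1}\cdot\|$. For $(b^\chi\cdot PJ)u_0$ we use here that it has time average zero.

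Lemma \ref{free} gives $\limsup\|\Lambda Ju\|\lesssim\delta$, and so $\limsup\|\one_{|y|\le R}Ju\|\lesssim R\delta$. The set $\{|y|\le R,\ J\ne1\}$ is covered by finitely many sets on which the variable of a larger subsystem $Y+\R\ell_\alpha$ is bounded. There $u\to0$ in $L^2$ by assumption. Since $\delta$ is arbitrary, \eqref{tube} follows.

\emph{Step 2.} Split $V=V'+V''$ by inserting $\eta(x_{\ell_\alpha}/R)$ in each term of $V'$. By \eqref{hardy} and \eqref{tube}, $\|\Lambda^{-1}V'u\|\to0$. Also $|V''|\lesssim R^{-1}$ and $\|\nabla(V''u)\|\lesssim R^{-1}$. Since $R$ is arbitrary, for each $\delta>0$
\begin{equation}\label{Vsmall}
\|\Lambda^{-1}Vu_\perp\|\to0,\qquad\|\Lambda^{-1}\one_{|p|>\delta}Vu\|\to0 .
\end{equation}
If $\lambda_*\ne0$, then $\Lambda\gtrsim1$, and the same splitting gives $\|\Lambda^{-1}Vu\|\to0$. Lemma \ref{free} with $Y=\{0\}$ then yields $\|\Lambda u\|\to0$, a contradiction.

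\emph{Step 3.} There remains the threshold case $\lambda_*=0$, in which $\lambda_\nu\in\Sigma$. The free operator commutes with $\one_{|p|>\delta}$. So \eqref{Vsmall} and Lemma \ref{free} give
\begin{equation}\label{low}
\|\Lambda\one_{|p|>\delta}u\|\to0\qquad\text{for every }\delta>0 .
\end{equation}
As $u_\perp$ is bounded in $\cH$, it follows that $\|\nabla u_\perp\|\to0$. Set $b_m=0$ for $|m|>M$. The equations of the nonzero modes become
\begin{equation}\label{modes}
(m+\lambda_\nu-c^2T)u_m=c\,b_m^\chi\cdot Pu_0+r_m,\qquad\|\Lambda^{-1}r\|\to0 .
\end{equation}
By \eqref{low} and $\lambda_\nu\to0$, we get $u_m=cm^{-1}b^\chi_m\cdot Pu_0+o(1)$ in $L^2$ for $0<|m|\le M$. Hence
\[
\Big\langle u_0,\sum_{m\neq0}b^\chi_{-m}\cdot Pu_m\Big\rangle=\sum_{m\ne0}\frac cm\int(b^\chi_{-m}\cdot k_d)(b^\chi_m\cdot k_d)|\hat u_0|^2dk+o(1)=o(1),
\]
because the terms $m$ and $-m$ cancel. Pairing the equation of the zero mode with $u_0$ now gives
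\[
c^2\|\nabla u_0\|^2+c\langle u_0,Vu_0\rangle-\lambda_\nu\|u_0\|^2\to0 .
\]
Multiply by $\bar c$ and take the imaginary part. The potential disappears, and \eqref{Sigma} yields $\|\nabla u_0\|^2+|\lambda_\nu|\|u_0\|^2\to0$. Then $\|\Lambda u_\perp\|\to0$ by \eqref{modes}. This contradicts $\|\Lambda u\|=1$.
\end{proof}

\subsection{The Fermi golden rule}

The sign we need is the mass balance for $(K-\lambda)u=f$:
\begin{equation}\label{FGR}
\Im\langle f,(K-\lambda)^{-1}f\rangle=\Im\lambda\,\|u\|^2\ge0\qquad(\Im\lambda>0).
\end{equation}
Its boundary value is formally $\pi\langle f,\delta(K-\lambda)f\rangle$, the counterpart of the quadratic form in the Fermi golden rule of \cite{Cu}.

\begin{proof}[End of the proof of Theorem \ref{bound}]
Let $r_0$ be the infimum of the $r>0$ such that both operators $K_{\pm\chi_0}-\lambda$ are invertible for all $\lambda\in\mu+\Sigma$ with $|\lambda-\mu|>r$. Put
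\[
\Omega=\{\lambda\in\mu+\Sigma:\ |\lambda-\mu|>r_0\}.
\]
By analytic continuation \eqref{id} holds on $\Omega$. The norms in \eqref{E} are finite at each point of $\Omega$, as one sees by applying the resolvent identity twice around $-i\partial_t+c^2T$. It suffices to show that they are bounded on $\Omega$. Indeed, if $r_0$ were positive, the resolvents would then extend across the arc $|\lambda-\mu|=r_0$, against the definition of $r_0$.

Suppose instead that there are $\lambda_\nu\in\Omega$ with
\[
N_\nu=\max_{\chi=\pm\chi_0}\|\Lambda\cR^\nu_\chi\Lambda\|\to\infty,\qquad \cR_\chi^\nu=(K_\chi-\lambda_\nu)^{-1},\quad\Lambda=\Lambda_{\lambda_\nu}.
\]
The sequence $\lambda_\nu$ is bounded. As above we assume $\lambda_\nu\to\lambda_*$ with $|\Re\lambda_*|\le1/2$. We also assume that the maximum is always attained at the same sign.

\emph{Step 1: limits of the resolvents.} Let $\cX^*$ be the dual of $\cX$ for the $L^2$ pairing. It contains the elements of $\cH$ with time average zero, and those with bounded support. The operators $\cR_\chi^\nu/N_\nu:\cX^*\to\cX$ are uniformly bounded. Along a subsequence they converge weakly to operators $\cZ_\chi$. Passing to the limit in the equations,
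\[
(K(i\theta,\chi)-\lambda_*)\cZ_\chi=0,\qquad(K(-i\theta,-\chi)-\bar\lambda_*)\cZ_\chi^*=0 .
\]
By \eqref{SF}, $\|\phi\|_{\cX}\lesssim\|\one_B\phi\|$ on the range of $\cZ_\chi$. Since $\one_B:\cX\to\cH$ is compact, $\cZ_\chi$ has finite rank.

For the sign attaining the maximum, \eqref{SF} gives $\|\one_B\cR_\chi^\nu\Lambda\|\gtrsim N_\nu$. Taking adjoints and using the adjoint version of \eqref{SF}, we get $\|\one_B\cR_\chi^\nu\one_B\|\gtrsim N_\nu$. By compactness, $\one_B\cR_\chi^\nu\one_B/N_\nu$ converges in norm. So $\cZ_\chi\neq0$ for this sign.

Let $\Pi$ be the projection on the modes $m\ge1$. By Lemma \ref{top} it is injective on the ranges of $\cZ_\chi$ and $\cZ_\chi^*$. Hence also $\Pi\cZ_\chi\Pi\ne0$ for this sign.

\emph{Step 2: the sign.} For $f,g\in\Pi\cA$, and for both signs of $\chi$, \eqref{id} gives
\[
\mathfrak q(g,f):=\lim_\nu N_\nu^{-1}\langle g,(K-\lambda_\nu)^{-1}f\rangle=\langle G_\chi^{-1}g,\cZ_\chi G_\chi f\rangle .
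\]
By Step 1 the form $\mathfrak q$ is nonzero and has finite rank. As $K$ is selfadjoint and $N_\nu\to\infty$, this forces $\lambda_*\in\R$. By \eqref{FGR}, $\Im\mathfrak q(f,f)\ge0$.

Suppose that $\mathfrak q(\cdot,g)=0$. Then for all $f$ and all $\sigma\in\C$,
\[
0\le\Im\mathfrak q(f+\sigma g,f+\sigma g)=\Im\big(\mathfrak q(f,f)+\bar\sigma\,\mathfrak q(g,f)\big),
\]
so $\mathfrak q(g,\cdot)=0$. Now fix $f$ with $\mathfrak q(\cdot,f)\neq0$. The functionals $g\mapsto\overline{\mathfrak q(f',g)}$, $f'\in\Pi\cA$, form a finite dimensional space. We have just shown that $\mathfrak q(\cdot,f)$ vanishes on their common kernel. So it is one of them: for some $f'$,
\[
\mathfrak q(g,f)=\overline{\mathfrak q(f',g)}\qquad\text{for all }g\in\Pi\cA .
\]

\emph{Step 3: outgoing is incoming.} Express the left side with $\chi_0$ and the right side with $-\chi_0$. Put
\[
\phi^+=\cZ_{\chi_0}G_{\chi_0}f\ne0,\qquad\phi^-=\cZ_{-\chi_0}^*G_{-\chi_0}^{-1}f' .
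\]
These elements of $\cX$ solve $(K(\pm i\theta,\chi_0)-\lambda_*)\phi^\pm=0$. Replacing $g$ by $O(\chi_0)g$, we obtain
\[
\langle S(-i\theta)g,\phi^+\rangle=\langle S(i\theta)g,\phi^-\rangle\qquad(g\in\Pi\cA).
\]
Since $\Pi\cA$ is a core for the selfadjoint operator $S(2i\theta)$ in $\Pi\cH$, this means that $\phi_m^+=S(2i\theta)\phi_m^-$ for $m\ge1$. Theorem \ref{rigid} gives $\phi^+=0$, a contradiction.
\end{proof}

\subsection{Separation of all pairs}

We now deduce Theorem \ref{thm}(b) from part (a) for all subsystems. We have no bound on the energy for large times. The next lemma takes its place.

\begin{lemma}\label{smooth}
Let $u$ solve \eqref{vel}, with potential $V$ or $V^Y$, and let $I$ be an interval of fixed length. Then, for $\ell\neq0$ and for the variable $y$ of any nonzero subsystem,
\begin{align}
\|W(x_\ell)u\|_{L^2(I,L^2)}&\lesssim\|W\|_{L^4(\R^3)}\|u(0)\|,\label{s1}\\
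\|\one_{|y|\le R}\one_{|p_y|>\rho}\,u\|_{L^2(I,L^2)}&\le C_R\,\rho^{-1/2}\|u(0)\|.\label{s2}
\end{align}
\end{lemma}
\begin{proof}
Without potential, the propagator $U_0(t,s)$ is $e^{i(t-s)\Delta}$ followed by a uniformly bounded translation. Then \eqref{s2} is the local smoothing estimate. The Strichartz estimate $L^{8/3}_tL^4(\R^3)$ and Minkowski's inequality give \eqref{s1}, even with $L^{8/3}$ in time.

Put $W_\alpha=|x_{\ell_\alpha}|^{-1/2}$, and note that $|\cdot|^{-1/2}\in L^4+L^\infty$. By duality,
\[
\Big\|\int_IU_0(0,s)W_\alpha F(s)\,ds\Big\|\lesssim\|F\|_{L^{8/5}(I,L^2)}.
\]
We use the Christ--Kiselev lemma \cite{CK}: an integral operator bounded from $L^{p_1}_t$ to $L^{p_2}_t$, $p_1<p_2$, stays bounded, with comparable bound, when its kernel is restricted to $s<t$. Suppose that an operator $B$ satisfies $\|BU_0(\cdot,0)f\|_{L^2(I,L^2)}\le\beta\|f\|$. Duhamel's formula then gives, for $H^2$ data,
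\[
\|Bu\|_{L^2(I,L^2)}\lesssim\beta\Big(\|u(0)\|+|I|^{1/8}\sum_\alpha\|W_\alpha u\|_{L^2(I,L^2)}\Big).
\]
Taking $B=W_\alpha$ and $I$ short, we bound the sum by $C\|u(0)\|$. Then we take for $B$ the operators in \eqref{s1} and \eqref{s2}, add finitely many short intervals, and use density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}(b)]
We have $|\psi|=|u|$, and we may assume $u(0)\in H^2$ with $\|u(0)\|=1$. For bounded $F\ge0$ put $\Av F=\limsup_{\tau\to\infty}\tau^{-1}\int_0^\tau F$. We prove, by descending induction on the nonzero subsystem $Y$, that
\begin{equation}\label{BY}
\Av\|\one_{|y|\le R}\,u(t)\|^2=0\qquad\text{for all }R .
\end{equation}
The case $Y=\R\ell_\alpha$ is \eqref{break}. By \eqref{s2}, it is enough to show that $\Av\|Bu(t)\|^2=0$ for each compact operator $B$ in the variable $y$, such as $\one_{|y|\le R}\one_{|p_y|\le\rho}$.

We first claim that for each fixed $\sigma>0$
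\begin{equation}\label{decouple}
\Av\|B(U-U_Y)(t+\sigma,t)u(t)\|=0 .
\end{equation}
For $Y=\R^n$ there is nothing to prove. Otherwise the vector in question is
\[
-i\sum_{\ell_\alpha\notin Y}\int_t^{t+\sigma}BU_Y(t+\sigma,s)\frac{q_\alpha}{|x_{\ell_\alpha}|}u(s)\,ds .
\]
Let $r>0$ be small. The region $|x_{\ell_\alpha}|<r$ contributes $O(r^{1/2})$, by duality and \eqref{s1} for $U$ and $U_Y$. The region $|x_{\ell_\alpha}|>1/r$ contributes $O(r)$. Both bounds are uniform in $t$.

In the remaining region the potential is bounded. The propagator $U_Y$ is the tensor product of $U^Y$ and a unitary operator in $y'$. By periodicity and strong continuity, the compact operators $BU^Y(t+\sigma,s)$, $t\le s\le t+\sigma$, form a norm compact set. So the part with $|y|>R'$ is uniformly small when $R'$ is large. On the set $\{|y|\le R',\ |x_{\ell_\alpha}|\le1/r\}$ we apply \eqref{BY} for the larger subsystem $Y+\R\ell_\alpha$. This proves \eqref{decouple}.

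A time shift changes the average over $[0,\tau]$ by $o(1)$. So \eqref{decouple} gives, for every integer $J\geq1$,
\begin{align*}
\Av\|Bu(t)\|^2&=\Av\frac1J\sum_{j=1}^J\|BU_Y(t+2\pi j,t)u(t)\|^2\\
&\le\sup_{0\le t\le2\pi}\Big\|\frac1J\sum_{j=1}^J(\cM^Y)^{-j}B_t^*B_t(\cM^Y)^j\Big\|,
\end{align*}
where $B_t=BU^Y(t,0)$. By part (a), $\cM^Y$ has no eigenvalues. The RAGE theorem, see \cite{EV,RS}, says that such averages of a compact operator then tend to $0$ in norm as $J\to\infty$. The convergence is uniform in $t$, because the $B_t$ form a norm compact set. This proves \eqref{BY}.
\end{proof}

\end{document}
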